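# Removing umbilics: prescribed indices, sharp regularity, and a counterexample to the conjectures of Toponogov and Milnor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Poincaré–Hopf formula is the only restriction on finite configurations of umbilics. Every closed oriented surface in $\mathbb R^3$ can be $C^1$-approximated by surfaces with prescribed umbilics and prescribed indices, and positive curvature can be preserved. In particular, ovaloids with exactly one umbilic are dense among convex surfaces. The examples exist in every non-quasianalytic Denjoy–Carleman class, and this is sharp. We also construct a complete convex plane whose principal curvatures differ everywhere by at least $1$. This disproves conjectures of Toponogov and Milnor.

## 1. Introduction

Surfaces are oriented and have no boundary. Their principal curvatures are $\kappa_1\ge\kappa_2$. An *ovaloid* is a closed connected surface of positive Gauss curvature. Positively curved surfaces are oriented so that $\kappa_2>0$.

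### Previous results

The Carathéodory conjecture asserts that every ovaloid has at least two umbilics. The Loewner conjecture asserts that an isolated umbilic has index at most $1$. Both hold for real-analytic surfaces, by Hamburger [Ha]; see also Ivanov [Iv]. Ando, Fujiyama and Umehara [AFU] found $C^1$ umbilics of arbitrarily high index.

In August 2026 Alpöge [Al], crediting J.-P. Smith, announced $C^\infty$ counterexamples to both conjectures. Ando and Umehara [AU] gave a simpler construction with proofs. These works produce surface germs with an umbilic of index $1+k/2$ for each $k\ge1$, and small perturbations of the round sphere with exactly one umbilic.

Two related conjectures concern complete surfaces.

* **Toponogov** [To]: every complete convex plane in $\mathbb R^3$ satisfies $\inf(\kappa_1-\kappa_2)=0$.
* **Milnor** (see [KO]): if a complete surface has no umbilics and $\inf(\kappa_1^2+\kappa_2^2)>0$, then its Gauss curvature changes sign or vanishes identically.

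Toponogov proved his conjecture when the total curvature is less than $2\pi$, and also under bounds on the curvatures and their gradients. Fontenele and Xavier [FX] proved that a complete positively curved surface has an umbilic if its shape operator $S$ satisfies $\inf|S|>0$ and $\sup|\nabla S|<\infty$.

### New results

Let $m=(m_k)_{k\ge0}$ be a positive logarithmically convex sequence with $m_0=1$. The *Denjoy–Carleman class* $\mathcal C_m$ consists of the smooth functions that locally satisfy
$$|\partial^\alpha u|\le C^{|\alpha|+1}|\alpha|!\,m_{|\alpha|}\quad\text{for all }\alpha .$$
It is an algebra, contains the analytic functions, and is closed under composition [BM, §§2, 4]. It is *non-quasianalytic* exactly when $\sum_{k\ge1} m_{k-1}/(km_k)<\infty$, and it then contains cutoff functions [Hö, §§1.3–1.4]. The Gevrey classes of all orders $s>1$ are non-quasianalytic.

**Theorem A.** *Let $M$ be a closed connected real-analytic surface and $f:M\to\mathbb R^3$ a smooth immersion. Let $p_1,\dots,p_n\in M$ be distinct points, $n\ge0$, and let $j_1,\dots,j_n\in\frac12\mathbb Z$ satisfy $\sum j_i=\chi(M)$. For every $\delta>0$ there is a smooth immersion $\tilde f$, $\delta$-close to $f$ in $C^1$, such that:*

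1. *its umbilics are exactly $p_1,\dots,p_n$, with indices $j_1,\dots,j_n$;*
2. *$\kappa_2-\delta\le\tilde\kappa_2\le\tilde\kappa_1\le\kappa_1+\delta$ at every point.*

*Moreover, $\tilde f$ can be chosen in any given non-quasianalytic class $\mathcal C_m$.*

For small $\delta$, embeddings remain embeddings and ovaloids remain ovaloids. Every convex body is a Hausdorff limit of bodies bounded by smooth ovaloids [Sc, §3.4]. Theorem A therefore has the following consequences.

* Every convex body is a Hausdorff limit of bodies bounded by ovaloids with exactly one umbilic.
* There are closed embedded surfaces of every genus with exactly one umbilic.
* For every $k\ge1$ there is an ovaloid with exactly two umbilics, of indices $1\pm k/2$.

One cannot replace $C^1$ by $C^2$, since an umbilic of nonzero index cannot be removed by a $C^2$-small perturbation.

**Theorem B.** *The following are equivalent:*

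* *(a) $\mathcal C_m$ is quasianalytic;*
* *(b) every isolated umbilic of a $\mathcal C_m$ surface has index at most $1$;*
* *(c) every $\mathcal C_m$ ovaloid has at least two umbilics.*

The implications (a)⇒(b)⇒(c) follow quickly from known theorems. The new content is the converse.

**Theorem C.** *There is a complete, properly embedded, smooth convex plane in $\mathbb R^3$ with positive Gauss curvature, bounded principal curvatures, and $\kappa_1-\kappa_2\ge1$ everywhere. Hence the conjectures of Toponogov and Milnor are false.*

Theorem C contradicts Theorem 1 of Guilfoyle and Klingenberg [GK], which asserts Toponogov's conjecture. Those authors state that their method closely follows their approach to the Carathéodory conjecture, which is now known to be false. We do not attempt to locate the error. Our example says nothing about Milnor's conjecture for nonpositively curved surfaces.

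### The main tool

Let $\mathrm{Sym}$ be the space of real matrices $A=\begin{pmatrix}a&b\\b&d\end{pmatrix}$, with the operator norm and eigenvalues $\lambda_1\ge\lambda_2$. Put
$$\mathcal B=\{A: b=0,\ a\le d\},\qquad \Delta(A)=\operatorname{dist}(A,\mathcal B).$$
The closed set $\mathcal B$ contains the scalar matrices, and
$$\Delta(A)\le\tfrac12(\lambda_1-\lambda_2),\quad\text{with equality if } b=0 \text{ and } a\ge d.\tag{1}$$

Given an immersion $f$ and a smooth line field $L$, let $A_f$ be the matrix of the second fundamental form in a positive orthonormal frame $(e_1,e_2)$ with $e_1\in L$. Changing the sign of the frame does not change this matrix, so $A_f:M\to\mathrm{Sym}$ is well defined and smooth. It lies in $\mathcal B$ exactly at umbilics and at points where $L$ is the $\kappa_2$-direction.

**Theorem D.** *For all $R,\delta>0$ there is $\gamma=\gamma(R,\delta)>0$ with the following property. Let $f:M\to\mathbb R^3$ be a smooth immersion of a possibly noncompact surface, with $|\kappa_1|,|\kappa_2|\le R$. Let $L$ be any smooth line field on $M$, and let $0<\varepsilon<1$. Then there is a smooth immersion $\tilde f$ such that:*

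* *(i) $|\tilde f-f|\le\varepsilon$, and $|d\tilde f(v)-df(v)|\le\varepsilon|df(v)|$ for all $v\in TM$;*
* *(ii) $\kappa_2-\delta\le\tilde\kappa_2\le\tilde\kappa_1\le\kappa_1+\delta$;*
* *(iii) $\Delta(A_{\tilde f})\ge\gamma$, and hence $\tilde\kappa_1-\tilde\kappa_2\ge2\gamma$;*
* *(iv) $\tilde f=f$ on every open set on which $\Delta(A_f)\ge\delta$.*

The proof builds on an idea from the periodic "seeds" of [Al, AU]. There, a product term confines the zeros of the mixed derivative to a grid, and functions of one variable separate the diagonal entries of the Hessian along that grid. We make this work around an arbitrary background matrix, with control of the eigenvalues. We then insert the result as a rapid oscillation, in the manner of Nash–Kuiper and Gromov [Gr].

Throughout, $\zeta:\mathbb R\to[0,1]$ is a fixed smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. "Periodic" means $2\pi$-periodic, and $\langle\cdot\rangle$ denotes the mean over a period.

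## 2. A periodic building block

**Lemma 1.** *For all $R,\delta>0$ there are $\gamma\in(0,\delta]$ and a smooth function $\phi(A;X,Y)$ on $\mathrm{Sym}\times\mathbb R^2$, periodic in $X$ and $Y$, with the following properties. If $\Delta(A)\ge\delta$, then $\phi(A;\cdot)=0$. If $|A|\le R$, then for all $X,Y$ the matrix $A'=A+D^2_{X,Y}\phi(A;X,Y)$ satisfies*
$$\lambda_2(A)-\delta\le\lambda_2(A')\le\lambda_1(A')\le\lambda_1(A)+\delta,\qquad \Delta(A')\ge\gamma .$$

*Proof.* Put $\tau=\delta/4$ and choose $\theta>0$ with $\theta(2R+2\tau)\le\tau/8$.

By rounding the corners of a triangle wave, choose smooth periodic functions $w(Y)$ and $q(Y)\in[0,1]$ such that
$$|w'|\le1,\qquad \langle q\rangle\le\theta,\qquad q=1\ \text{ wherever }|w'|\ne1 .$$
Next choose a smooth function $p(t,X)\in[0,1]$, periodic in $X$, such that
$$\langle p(t,\cdot)\rangle\le\theta\ \text{ for all }t,\qquad p=1\ \text{ wherever }\cos^2X=t^2 .$$
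A sufficiently narrow bump function of $\cos^2X-t^2$ will do. Let $P(t,X)$ and $Q(Y)$ be the periodic solutions with mean zero of
$$P_{XX}=p-\langle p(t,\cdot)\rangle,\qquad Q''=q-\langle q\rangle .$$
Choose $\eta\in(0,\tau]$ so that $\eta\,|D^2(w(Y)\sin X)|\le\tau/8$ everywhere. Set
$$t=b/\eta,\qquad \Lambda=d-a+2\tau,\qquad \chi=\zeta(t^2)\,\zeta\big((a-d)/\tau\big),$$
and define
$$\phi=\chi\Big[\eta\,w(Y)\sin X+\Lambda\big(P(t,X)-Q(Y)\big)\Big].$$

If $\chi\neq0$, then $|b|<\sqrt2\,\tau$ and $a-d<2\tau$, so $\Delta(A)<(\sqrt2+1)\tau<\delta$. This proves the first assertion.

Now let $|A|\le R$. If $\chi=0$, then $A'=A$, and $A\notin\mathcal B$ because $\chi=1$ on $\mathcal B$. Suppose that $\chi\ne0$. Then $0<\Lambda\le2R+2\tau$, and
$$A'=A+\chi\Lambda\begin{pmatrix}p&0\\0&-q\end{pmatrix}+E,\qquad |E|\le\tau/4 .$$
We have $a+\chi\Lambda p\in[a,d+2\tau]$ and $d-\chi\Lambda q\in[a-2\tau,d]$. Both $a$ and $d$ lie in $[\lambda_2(A),\lambda_1(A)]$. So the eigenvalues of $A'$ lie within $2\tau+|b|+\tau/4<\delta$ of this interval.

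Let $a',b',d'$ be the entries of $A'$. The off-diagonal entry is exactly
$$b'=\eta\big(t+\chi\,w'(Y)\cos X\big).$$
Suppose $b'=0$. Then $|t|\le1$, so $\zeta(t^2)=1$. There are two cases.

* If $a-d\ge\tau$, then $a'-d'\ge\tau-\tau/2>0$.
* If $a-d<\tau$, then $\chi=1$. Either $q=1$, or else $|w'|=1$, in which case $\cos^2X=t^2$ and $p=1$. Hence $a'-d'\ge a-d+\Lambda-\tau/2>0$.

Thus $A'\notin\mathcal B$ in all cases. Compactness of $\{|A|\le R\}\times(\mathbb R/2\pi\mathbb Z)^2$ gives $\gamma$. ∎

## 3. Proof of Theorem D

**Constants.** Put $\delta_0=\delta/6$. For $k=0,1,2$ in turn, apply Lemma 1 to $(R+\delta,\delta_k)$, obtaining $\phi_k$ and $\gamma_k$, and put $\delta_{k+1}=\gamma_k/2$. The numbers $\delta_k$ decrease. Set $\gamma=\delta_3$. It depends only on $R$ and $\delta$.

Choose $\sigma>0$ such that
$$|T^{\top}HT-H|\le\gamma/2\tag{2}$$
whenever $|T-\mathrm{Id}|\le2\sigma$ and $H$ is a value of some $D^2_{X,Y}\phi_k(A;\cdot)$ with $|A|\le R+\delta$.

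**A cover with three colours.** Each point of $M$ has a chart in which the matrix $T$ with columns $e_1,e_2$ satisfies $|T-\mathrm{Id}|<\sigma$. Triangulate $M$ so finely that each closed vertex star lies in such a chart.

Let $V_\alpha$ be the open vertex stars of the barycentric subdivision. They form a locally finite cover, and each has compact closure in one of our charts, which we fix. Colour $V_\alpha$ by the dimension of the simplex whose barycentre is its centre. Distinct sets of the same colour are disjoint. Choose open sets $W_\alpha\Subset V_\alpha$ that still cover $M$, and functions $\psi_\alpha\in C_c^\infty(V_\alpha,[0,1])$ equal to $1$ on $W_\alpha$.

**Three perturbations.** Let $f_0=f$. Given $f_k$, with unit normal $\nu_k$, put $f_{k+1}=f_k+v\nu_k$. On each $V_\alpha$ of colour $k$, with coordinate $z\in\mathbb R^2$, we take
$$v(z)=s_\alpha^2\,\psi_\alpha(z)\,\phi_k\big(A_{f_k}(z);z/s_\alpha\big),$$
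and we take $v=0$ elsewhere. The constants $s_\alpha>0$ are chosen below.

Write $H(z)=(D^2_{X,Y}\phi_k)(A_{f_k}(z);z/s_\alpha)$. As $s_\alpha\to0$, uniformly on $\operatorname{supp}\psi_\alpha$,
$$v=O(s_\alpha^2),\qquad Dv=O(s_\alpha),\qquad D^2v=\psi_\alpha H+O(s_\alpha).$$
So the differential, the normal and the frame change by $O(s_\alpha)$, while
$$D^2f_{k+1}=D^2f_k+\psi_\alpha H\,\nu_k+O(s_\alpha).$$
If $T_k$ is the frame matrix of $f_k$, it follows that
$$A_{f_{k+1}}=A_{f_k}+\psi_\alpha T_k^{\top}HT_k+O(s_\alpha).$$

Assume inductively that $|A_{f_k}|\le R+\delta$ and that $|T_k-\mathrm{Id}|<2\sigma$ on every $\overline{V_\beta}$. Only finitely many $\overline{V_\beta}$ meet $\operatorname{supp}\psi_\alpha$. We can therefore choose each $s_\alpha$ so small that the frame bound persists and the step uses at most a third of the allowance in (i). By (2), we can also arrange
$$|A_{f_{k+1}}-(A_{f_k}+\psi_\alpha H)|\le\gamma\quad\text{on }V_\alpha .\tag{3}$$

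The function $\lambda_1$ is convex and $\lambda_2$ is concave. So Lemma 1 and (3) show that this step enlarges the interval of principal curvatures by at most $\delta_k+\gamma\le\delta/3$ at each end. This closes the induction and proves (i) and (ii) for $\tilde f=f_3$.

Step $l$ changes nothing on an open set where $\Delta(A_{f_l})\ge\delta_l$. This proves (iv).

Finally, on a set $W_\alpha$ of colour $k$, Lemma 1 and (3) give
$$\Delta(A_{f_{k+1}})\ge\gamma_k-\gamma\ge\delta_{k+1}\ge\gamma .$$
The later steps therefore change nothing on $W_\alpha$. Since these sets cover $M$, (iii) follows. ∎

## 4. Proof of Theorem C

We start from a convex plane asymptotic to a cylinder and make it uniformly convex along a helix. Theorem D can then be applied near the cap and the helix without losing convexity.

**The initial surface.** Let $\Sigma$ be the graph $z=-\log(1-x^2-y^2)$ over the unit disc. It is a complete plane of positive curvature.

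Put $e=(\cos\theta,\sin\theta,0)$. For a function $h(\theta,z)$, periodic in $\theta$, consider the map
$$f_h=h\,e+h_\theta\,e_\theta+(0,0,z).$$
Where $h+h_{\theta\theta}>0$ it is an immersion, with unit normal $((0,0,h_z)-e)/\sqrt{1+h_z^2}$ and fundamental forms
$$\mathrm I=\big((h+h_{\theta\theta})\,d\theta+h_{\theta z}\,dz\big)^2+(1+h_z^2)\,dz^2,\qquad
\mathrm{II}=\frac{(h+h_{\theta\theta})\,d\theta^2-h_{zz}\,dz^2}{\sqrt{1+h_z^2}} .\tag{4}$$
Both forms depend only on the 2-jet of $h$.

Away from its vertex, $\Sigma$ corresponds to $h_0(z)=\sqrt{1-e^{-z}}$. We have $h_0''<0$, and on $\Sigma$
$$\kappa_1-\kappa_2=\frac{1-e^{-z}/2}{h_0\,(1+h_0'^2)^{3/2}} .$$
For $z\ge1$ this has a positive lower bound, and the 2-jets of $h_0$ lie in a compact subset of $\{h+h_{\theta\theta}>0\}$.

**A helical ridge.** Choose a smooth convex function $\Psi$ on $\mathbb R$ with $\Psi=0$ on $[1,\infty)$, $\Psi''=0$ on $(-\infty,-1]$, and $\Psi''(0)=1$. Put $\xi=1-\zeta$. For $z\ge0$ define
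$$w(t,z)=\xi(t)\,e^{-2t}\,\Psi\big(e^t(z-t)\big),\qquad V(\theta,z)=\sum_{n\in\mathbb Z}w(\theta+2\pi n,z).$$
The terms of the sum are of three kinds.

* Terms with $t\le1$ or $z-t\ge e^{-t}$ vanish.
* Terms with $t>1$ and $z-t\le-e^{-t}$ equal $\xi(t)\big(c_0e^{-2t}+c_1e^{-t}(z-t)\big)$ for fixed constants $c_0,c_1$. Since $0\le z\le t$, these terms and each of their derivatives are $O(te^{-t})$.
* At most one term has $t>1$ and $|z-t|<e^{-t}$. In this range the first and second derivatives of $e^t(z-t)$ are $O(e^t)$. So the derivatives of $w$ of order at most two are uniformly bounded.

Hence $V$ is smooth, periodic in $\theta$, and bounded in $C^2$. Moreover,
$$V_{zz}\ge0\ \text{ everywhere},\qquad V_{zz}(t,t)\ge1\ \text{ for }t\ge2 .$$

Let $h=h_0-\mu\,\xi(z)V$, where $\mu>0$ is small. Define $f:\Sigma\to\mathbb R^3$ to be $f_h$ for $z>0$ and the inclusion for $z\le1$. The two definitions agree on the overlap.

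By (4), for small $\mu$ the map $f$ is an immersion whose metric is uniformly comparable to that of $\Sigma$. Its principal curvatures are bounded, and $\kappa_1-\kappa_2$ has a positive lower bound on $\{z\ge1\}$. Also $h_{zz}<0$: on $\{1\le z\le2\}$ by compactness, and on $\{z\ge2\}$ because $V_{zz}\ge0$. Thus $\kappa_2>0$ everywhere.

Fix such a $\mu$. At the points $(\theta,z)=(t,t)$ with $t\ge2$ we have $-h_{zz}\ge\mu$. So by (4) there is $c>0$ such that
$$\kappa_1-\kappa_2\ge c\ \text{ on }\{z\ge1\},\qquad \kappa_2\ge c\ \text{ on }\Gamma:=\{z\le2\}\cup\{(t,t):t\ge2\}.$$

**Removing the umbilics.** The open set
$$G=\Sigma\setminus\Gamma\cong\{(\theta,z):z>2,\ z<\theta<z+2\pi\}$$
is simply connected and contains no umbilic of $f$. Fix a global orthonormal frame on the plane $\Sigma$ for the metric induced by $f$. Relative to this frame, the $\kappa_1$-direction on $G$ has a smooth real-valued angle $\vartheta$.

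Let $L$ be the line field with angle $\zeta(4\kappa_2/c)\,\vartheta$ on $G$ and angle $0$ on $\Gamma$. It is smooth, because $\kappa_2$ is smooth on $G$ and the cutoff vanishes near $\Gamma$.

Apply Theorem D with $\delta=c/8$ and $\varepsilon=1/2$. On the open set $\{\kappa_2<c/4\}\subset G$, the field $L$ is the $\kappa_1$-direction, so $\Delta(A_f)\ge c/2$ by (1). On this set $\tilde f=f$, and hence $\tilde\kappa_2>0$. Everywhere else, (ii) gives $\tilde\kappa_2\ge c/8$.

So $\tilde f$ has positive Gauss curvature. It is complete by (i), has bounded principal curvatures by (ii), and satisfies $\tilde\kappa_1-\tilde\kappa_2\ge2\gamma$ by (iii). By Stoker's theorem [St], a complete connected noncompact immersed surface of positive curvature in $\mathbb R^3$ is a properly embedded plane bounding a convex set. Rescaling by the factor $2\gamma$ completes the proof. ∎

## 5. Local models in every non-quasianalytic class

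In this section $z=x+iy$ and $W=X+iY$ are complex variables, and $\partial_z,\partial_W$ are Wirtinger derivatives.

**Proposition 2.** *Let $\mathcal C_m$ be non-quasianalytic and let $j\in\frac12\mathbb Z$. There is a real function $U\in\mathcal C_m$, defined near $0$, with $U=O(|z|^3)$, whose graph has an isolated umbilic of index $j$ at the origin.*

It suffices to find $U\in\mathcal C_m$ with $U=O(|z|^3)$ such that, on a punctured disc,
$$|U_{zz}|\ge c\,|D^2U|>0\quad\text{and}\quad U_{zz}\text{ has winding number }-2j .\tag{5}$$
Indeed, the top eigenline of a nonscalar matrix $A$ has angle $\frac12\arg(a-d+2ib)$, and for $A=D^2U$ we have $a-d+2ib=4\overline{U_{zz}}$. In the frame obtained by orthonormalizing $\partial_x,\partial_y$, the second fundamental form of the graph is $D^2U+o(|D^2U|)$ as $z\to0$. So (5) gives an isolated umbilic of index $j$.

For $j=1$ take $U=|z|^4$. From now on $j\ne1$. As in [Al, AU], we compose a periodic seed with a power of $z$. To reach every non-quasianalytic class, we also let the frequency of the seed vary continuously.

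### Seeds of every frequency

**Lemma 3.** *There are constants $c,C>0$ and real functions $F_s(X,Y)$, depending continuously on $s>0$, with the following properties.*

1. *$F_s(-W)=F_s(W)$, and $|D^iF_s|\le Cs^{i-2}$ for $i=0,1,2$.*
2. *$|\partial_W^2F_s|\ge c$ and $|\partial_W^2F_s-\partial_W^2F_{s'}|\le C|\log(s/s')|$.*
3. *$F_s$ extends to an entire function of $(X,Y)\in\mathbb C^2$, with $|F_s|\le Cs^{-2}e^{Cs(|\operatorname{Im}X|+|\operatorname{Im}Y|)}$.*

*Proof.* For $1\le s\le2$ put
$$\alpha_s(X)=(2-s)\cos X+(s-1)\cos2X,\qquad \beta_s(X)=\int_0^X\alpha_s .$$
Then $|\alpha_s|\le 1$, $|\beta_s|\le1$ and $|\alpha_s'|\le2$. Each $\alpha_s$ has finitely many zeros in a period. By Dini's theorem there is an integer $n$ such that $q_s=(1-\alpha_s^2)^n$ has mean at most $1/4$ for all $s\in[1,2]$.

Let $a_s$ be the even trigonometric polynomial of mean zero with $a_s''=q_s-\langle q_s\rangle$. Put
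$$F_s=\beta_s(X)\beta_s(Y)+10\big(a_s(X)-a_s(Y)\big).$$
If $(F_s)_{XY}=\alpha_s(X)\alpha_s(Y)$ vanishes, then $q_s(X)+q_s(Y)\ge1$, and so
$$(F_s)_{XX}-(F_s)_{YY}\ge10\left(1-\tfrac12\right)-4=1 .$$
Thus $\partial_W^2F_s$ has no zeros.

These $F_s$ are even trigonometric polynomials of bounded degree, with coefficients polynomial in $s$. So all three properties hold for $s,s'\in[1,2]$. Finally, $F_2(W)=F_1(2W)/4$. The rule $F_{2s}(W)=F_s(2W)/4$ therefore extends the family continuously to all $s>0$, and it preserves the three properties. ∎

### Definition of $U$

The numbers $\epsilon_k=m_{k-1}/m_k$ are nonincreasing, and $\sum\epsilon_k/k<\infty$. For $t>0$ define
$$r(t)=\sum_{k\ge1}\frac{\epsilon_k}{k+t},\qquad \rho(t)=t\,|r'(t)|,\qquad \omega(t)=\frac1{|r'(t)|}=\frac t{\rho(t)} .$$
The function $r$ decreases strictly to $0$ and extends holomorphically to $\operatorname{Re}t>0$. Termwise comparison gives
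$$\rho\le r,\qquad 0\le t\,r''\le2|r'|,\qquad \sum_{k\le t}\epsilon_k\le4t\,\rho(t).\tag{6}$$

Fix an integer $\ell\ge|j|+2$, and let $N\ge1$ be a constant to be chosen. Put
$$\Omega(t)=N\,r(t)^j\,\omega(t),\qquad g(u)=u^\ell+u^{-\ell}.$$
By (6), $|d\log\Omega/d\log t|\le\ell$. Hence
$$\Big|\log\frac{\Omega(ut)}{\Omega(t)}\Big|\le\ell\,|\log u|,\qquad \frac1{g(u)}\le\frac{\Omega(ut)}{\Omega(t)}\le g(u).\tag{7}$$

For small $z\neq0$, define $t=t(z)\ge1$ by $r(t)=|z|$. Then $t\to\infty$ as $z\to0$. Let $W(z)=z^{1-j}/(1-j)$, which is defined up to sign. Set $U(0)=0$ and
$$U(z)=\int_0^\infty e^{-E}\,F_{\Omega(\tau)}\big(W(z)\big)\,\frac{d\tau}\tau,\qquad E=t\,g(\tau/t)=\tau^\ell t^{1-\ell}+\tau^{-\ell}t^{1+\ell}.\tag{8}$$
The integrand is single-valued because the seeds are even. The estimates below justify convergence and differentiation under the integral.

### Proof of (5)

In this subsection, constants are independent of $N$, $z$ and $\tau$. Write $u=\tau/t$, $g=g(u)$, $r=|z|$, $\omega=\omega(t)$ and $F=F_{\Omega(\tau)}$.

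By (6), we have $1/r\le\omega/t$, $|Dt|=\omega$ and $|D^2t|\le3\omega^2/t$. Therefore
$$|DE|\le Cg\,\omega,\qquad |D^2E|\le Cg\,\omega^2,\qquad |W'|=r^{-j},\qquad |W''|\le C\omega\, r^{-j}.$$
By Lemma 3 and (7),
$$|F|\le C\Big(\frac{g\,r^{-j}}{N\omega}\Big)^2,\qquad |DF|\le C\,\frac{g\,r^{-j}}{N\omega},\qquad |D^2F|\le C .$$
Differentiate the integrand of (8) twice. Every term that does not contain $D^2F$ is bounded by $CN^{-1}g^4r^{-2j}e^{-E}$. In the derivative $\partial_z^2$, the remaining term is $e^{-E}z^{-2j}(\partial_W^2F)(W)$.

Put $Z(t)=\int_0^\infty e^{-tg(u)}\,du/u$. Since $g$ has its unique minimum at $u=1$, the probability measures $Z(t)^{-1}e^{-tg(u)}\,du/u$ concentrate there as $t\to\infty$. Since $g^4e^{-g}$ is integrable against $du/u$, the mean of $g^4$ tends to $16$ and the mean of $|\log u|$ tends to $0$.

Using Lemma 3(2) and (7), we obtain, as $z\to0$,
$$U_{zz}=Z(t)\,z^{-2j}\Big[(\partial_W^2F_{\Omega(t)})(W(z))+O(1/N)+o(1)\Big],\qquad |D^2U|\le C\,Z(t)\,r^{-2j}.$$
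Fix $N$ so large that, for small $z$, the errors in the bracket total less than $c/2$, where $c$ is the constant of Lemma 3. The inequality in (5) follows.

On a small circle about $0$, the value of $t$ is constant. The function $\partial_W^2F_{\Omega(t)}$ is even and nowhere zero, so it is a continuous nowhere-zero function of $W^2\in\mathbb C$. The closed loop $W(z)^2$ is contractible in $\mathbb C$. Hence the bracket has winding number $0$, and $U_{zz}$ has winding number $-2j$. This proves (5).

### Proof that $U\in\mathcal C_m$

Constants may now depend on $N$. Fix a small $z_0\ne0$, and write $t_0=t(z_0)$, $r_0=|z_0|$ and $\rho_0=\rho(t_0)\le r_0$. We extend $U$ holomorphically in $(x,y)$ to the polydisc $\Pi\subset\mathbb C^2$ of radius $\sigma\rho_0$ about $z_0$. Here $\sigma>0$ is small and independent of $z_0$.

On $\Pi$, the quantities $x+iy$ and $x-iy$ stay within $2\sigma\rho_0$ of $z_0$ and $\bar z_0$. So the real functions $|z|$, $X(z)$ and $Y(z)$ extend holomorphically to $\Pi$. The first varies by at most $C\sigma\rho_0$. The other two vary by at most $C\sigma\rho_0r_0^{-j}$.

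For complex $t$ with $|t-t_0|\le t_0/2$ we have $|k+t|\ge(k+t_0)/2$, and so $|r''(t)|\le16|r'(t_0)|/t_0$. Thus the function
$$v\longmapsto\frac{r_0-r\big(t_0(1+v)\big)}{\rho_0},\qquad |v|\le\tfrac12,$$
has value $0$ and derivative $1$ at $v=0$, and its second derivative is bounded by $16$. It therefore has a holomorphic inverse, with derivative bounded by $2$, on a disc about $0$ of universal radius. Consequently $t(z)$ extends holomorphically to $\Pi$, with $|t/t_0-1|\le C\sigma$.

Put $E_0=t_0\,g(\tau/t_0)$. By (7) and the expression for $E$ in (8), on $\Pi$ we have
$$|E-E_0|\le C\sigma E_0,\qquad \Omega(\tau)\big(|\operatorname{Im}X|+|\operatorname{Im}Y|\big)\le C\sigma E_0 .$$
Also, by (7),
$$\Omega(\tau)^{-1}\le g(\tau/t_0)\,t_0^\ell/\Omega(1)\le CE_0^\ell .$$
Fix $\sigma$ small enough. By Lemma 3(3), the integrand of (8) is then bounded on $\Pi$ by $CE_0^{2\ell}e^{-E_0/2}\le C'e^{-E_0/3}$.

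Since $t_0\ge1$ and $g\ge2$, we have $E_0\ge2t_0+g(\tau/t_0)-2$. So $U$ extends holomorphically to $\Pi$, with $|U|\le Ce^{-t_0/2}$. Cauchy's estimates give, for $|\alpha|=k$,
$$|\partial^\alpha U(z_0)|\le C\,k!\,(\sigma\rho_0)^{-k}e^{-t_0/2}.$$

By (6) and monotonicity, $\epsilon_i\le4t_0\rho_0/\lfloor t_0\rfloor\le8\rho_0$ for $i>t_0$. Using $y\le e^y$ for the remaining factors, we get
$$\frac1{m_k(16\rho_0)^k}=\prod_{i=1}^k\frac{\epsilon_i}{16\rho_0}\le\exp\Big(\sum_{i\le t_0}\frac{\epsilon_i}{16\rho_0}\Big)\le e^{t_0/4}.$$
Therefore
$$|\partial^\alpha U(z_0)|\le C\,(16/\sigma)^k\,k!\,m_k\,e^{-t_0/4}.$$
Every derivative tends to $0$ as $z_0\to0$. Hence $U$ is smooth, flat at $0$, and of class $\mathcal C_m$. This proves Proposition 2. ∎

## 6. Proof of Theorem A

Fix a non-quasianalytic class $\mathcal C_m$. We modify $f$ three times, calling the result $f$ each time. Each modification is arbitrarily small in $C^1$ and enlarges the intervals $[\kappa_2,\kappa_1]$ by an arbitrarily small amount.

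**Step 1: inserting the models.** Let $p=p_i$ and $\kappa=\kappa_1(p)$. After a rigid motion, there is an analytic chart $z$ centred at $p$ in which $f(z)=(z,0)+O(|z|^2)$, with normal $(0,0,1)$ at $p$.

Take $U$ from Proposition 2 with $j=j_i$. Put $b=(0,0,\kappa/2)$ and
$$\Phi(w)=\frac{w+|w|^2b}{1+2\,b\cdot w+|b|^2|w|^2},\qquad G_i(z)=\Phi\big(z,U(z)\big).$$
The map $\Phi$ is a Möbius transformation, so it preserves umbilics and principal directions. Thus $G_i$ is a $\mathcal C_m$ immersion near $0$ with an isolated umbilic of index $j_i$. It satisfies
$$G_i(z)=\big(z,\tfrac\kappa2|z|^2\big)+O(|z|^3).$$

For small $s>0$ let $\chi_s(z)=\zeta(s\log(1/|z|))$. This function vanishes near $0$, equals $1$ for $|z|\ge e^{-1/s}$, and satisfies $|D^k\chi_s|\le Cs|z|^{-k}$ for $k=1,2$. Put
$$f_s=\chi_sf+(1-\chi_s)G_i .$$
The maps $f$ and $G_i$ have the same 1-jet at $0$. So $f_s\to f$ in $C^1$ as $s\to0$, and uniformly on $|z|\le e^{-1/s}$,
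$$Df_s=Df(0)+o(1),\qquad D^2f_s=\chi_sD^2f(0)+(1-\chi_s)D^2G_i(0)+o(1).$$
On this shrinking disc, the second fundamental form of $f_s$ is within $o(1)$ of a convex combination of $\mathrm{II}_f(p)$ and $\kappa\,\mathrm{Id}$. Its principal curvatures therefore lie within $o(1)$ of $[\kappa_2(p),\kappa_1(p)]$. We make this replacement at each $p_i$, with $s$ small.

**Step 2: removing all other umbilics.** Choose disjoint closed discs $D_i$ about the $p_i$ such that, on a neighbourhood of $D_i$, we have $f=G_i$ and $p_i$ is the only umbilic.

The $\kappa_1$-direction on $\bigcup_i(D_i\setminus\{p_i\})$ extends to a smooth line field $L$ on $M\setminus\{p_1,\dots,p_n\}$. Indeed, since $M$ is connected, the only obstruction is the relative Euler number of the circle bundle of tangent lines. This number is $2\chi(M)-2\sum j_i=0$.

Choose smaller closed discs $D_i'\subset\operatorname{int}D_i$ about the $p_i$. By (1), $\Delta(A_f)$ has a positive lower bound on the annuli $D_i\setminus D_i'$. Apply Theorem D on $M\setminus\bigcup D_i'$, with both of its parameters small and with its $\delta$ below this bound. By (iv), the result equals $f$ on the open annuli, so it extends by $f$ over the discs. By (iii), its only umbilics are the $p_i$.

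**Step 3: regularity.** Choose $\psi\in\mathcal C_m(M)$ supported in $\bigcup\operatorname{int}D_i$ and equal to $1$ near each $p_i$. Analytic maps $M\to\mathbb R^3$ are $C^2$-dense among smooth maps [Hi, Ch. 2, §5]. Choose an analytic map $f^a$ that is $C^2$-close to $f$, and put
$$\tilde f=\psi f+(1-\psi)f^a .$$
Since $f=G_i$ on $D_i$, the map $\tilde f$ is of class $\mathcal C_m$. The difference $\tilde f-f$ is $C^2$-small and is supported in a fixed compact set containing no umbilic of $f$. So $\tilde f$ has the same umbilics and indices as $f$. ∎

## 7. Proof of Theorem B

The implication (b)⇒(c) follows from the Poincaré–Hopf theorem. For (c)⇒(a), suppose that $\mathcal C_m$ is non-quasianalytic. Theorem A, applied to the round sphere with one point of index $2$, then contradicts (c).

For (a)⇒(b) we use two published results, which are needed nowhere else in this paper.

* **Hamburger's theorem** [Ha, Iv]. An isolated umbilic of a real-analytic surface has index at most $1$.
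* **The Łojasiewicz inequality** [BM, §§4, 6]. Let $\mathcal C_m$ be quasianalytic, and let $u$ belong to the union of the classes defined by the shifted sequences $(m_{k+l})_k$, $l\ge0$. If $0$ is an isolated zero of $u$, then $|u(z)|\ge c|z|^N$ near $0$, for some $c>0$ and some integer $N$.

This union of classes is an algebra containing all derivatives of $\mathcal C_m$ functions.

Let $f$ be a $\mathcal C_m$ immersion with an isolated umbilic at $0$. Put $g_{ab}=f_a\cdot f_b$ and $h_{ab}=f_{ab}\cdot(f_1\times f_2)$, where subscripts on $f$ denote partial derivatives. The vector
$$\mathcal U(f)=\big(g_{11}h_{22}-g_{22}h_{11},\ g_{11}h_{12}-g_{12}h_{11}\big)$$
is a polynomial in the 2-jet of $f$, and it vanishes exactly at umbilics. The Łojasiewicz inequality for $|\mathcal U(f)|^2$ gives $|\mathcal U(f)|\ge c|z|^N$ near $0$, for some integer $N\ge1$.

Let $P$ be the Taylor polynomial of $f$ of degree $N+2$. For $0\le s\le1$, the 2-jet of $f+s(P-f)$ differs from that of $f$ by $O(|z|^{N+1})$. So these maps are immersions without umbilics on one fixed punctured disc, and the index at $0$ does not depend on $s$. For $s=1$ the surface is analytic, so this index is at most $1$. ∎
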